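\documentclass[11pt,oneside]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\PT}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\SSum}{\textsc{Subset-Sum}}

\title{An Elementary Proof of the Hardness of\\ Approximate Pure Horn CNF Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boros and Gruber proved that, unless $\PT=\NP$, neither the minimum number of clauses nor the minimum number of
literals of a pure Horn function on $n$ variables can be approximated in polynomial time within
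$2^{\log^{1-o(1)}n}$, even for pure Horn 3-CNFs with $O(n^{1+\varepsilon})$ clauses. Their proof rests on
probabilistically checkable proofs (PCPs) with sub-constant error. We give a short proof that starts from the exact
\SSum{} problem and uses no PCP and no earlier inapproximability result. It yields the larger factor
$n^{c\varepsilon}$ for every $\varepsilon\in(0,1]$, where $c>0$ is an absolute constant, and so confirms their
conjecture that some polynomial factor is hard. Their sub-exponential time results follow from the same reduction.
\end{abstract}

\section{Introduction}\label{sec:intro}
A pure Horn CNF is a list of rules, each saying that if certain variables are true then so is one more. Such lists
describe knowledge bases, functional dependencies and closure systems, and in each setting one would like to replace
a given list by a shortest equivalent one. Length is usually measured in clauses or in literal occurrences. Exact
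minimization is NP-hard for both measures, even when every clause has at most three literals (see Boros et
al.~\cite{BCK13}). This paper is about how well the two minima can be approximated.

\subsection*{Previous Work}
Hammer and Kogan~\cite{HK93} gave approximation algorithms with ratio $n-1$ for clauses and $\binom n2$ for
literals. Boros, \v{C}epek and Makino~\cite{BCM26} recently lowered the first ratio to $(1/4+\delta)n$ for any
$\delta>0$.

Bhattacharya et al.~\cite{BDMT10} ruled out the ratio $2^{\log^{1-\varepsilon}n}$ for clauses, assuming that NP has
no quasi-polynomial time algorithms. Boros and Gruber~\cite{BG14} ruled out $2^{\log^{1-o(1)}n}$ assuming only
$\PT\ne\NP$, for both measures, and for 3-CNFs of nearly linear size. They also obtained smaller factors against
sub-exponential time, and conjectured that a polynomial factor is hard in polynomial time. These are still the lower
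bounds reported in~\cite{BCM26}, and we know of no other proof of the theorem of Boros and Gruber.

Both reductions import their gap from the theory of PCPs. Boros and Gruber use the \textsc{Label-Cover} theorems of
Dinur and Safra~\cite{DS04}, Moshkovitz and Raz~\cite{MR10}, and Dinur and Harsha~\cite{DH13}. They then determine
the shape of minimum representations by means of exclusive sets of implicates, and repeat the analysis after adding
gadgets that shorten the clauses.

Our proof passes through the problem of satisfying a monotone circuit with few true inputs, introduced by
Alekhnovich et al.~\cite{ABMP01}. Dinur and Safra~\cite{DS04} showed, again from a PCP, that it is NP-hard to
approximate within $2^{\log^{1-o(1)}n}$. Umans~\cite{U99} obtained a polynomial factor for a variant in which the
circuit computes a monotone function but may contain negations. We need circuits without negations.

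\subsection*{Our Results and Techniques}
We show that there is a constant $c>0$ such that, for every $\varepsilon\in(0,1]$, both minima are NP-hard to
approximate within $n^{c\varepsilon}$ on pure Horn 3-CNFs with at most $n^{1+\varepsilon}$ clauses
(Theorem~\ref{thm:main}). The only outside results used are the NP-completeness of \SSum{} and Chebyshev's bound on
the $k$-th prime. There are two steps.

The first step creates the gap. Horn rules can simulate monotone circuits of any depth, so we may check a solution
by a long computation and have no need for the local tests of a PCP. We write the dynamic program for
\SSum{}~\cite{B57} as a monotone circuit that sees partial sums only modulo small primes. Each input permits the use
of one residue class. If few classes are permitted, then only a short list of partial sums is alive at each stage.
Some prime distinguishes all members of that list, and this keeps the computation correct for one more stage.

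The closest earlier argument that we know is due to Marx~\cite{M13}; see also Guruswami et al.~\cite{GLRZ26}. He
creates a gap for monotone circuits by a conjunction over a family of hash functions, one of which is injective on
any given small set. His construction is exponential in the weight of the solution. We use such a conjunction at
every stage of a dynamic program and apply the injectivity to the list of live partial sums, which keeps the size
polynomial. Hashing modulo primes is the fingerprinting technique of Karp and Rabin~\cite{KR87}, and our recurrence
resembles the path consistency rule of Montanari~\cite{M74}.

The second step turns any monotone circuit into a pure Horn 3-CNF. It keeps three ideas from the reductions
in~\cite{BDMT10,BG14}: many source variables that each pay for a solution, feedback from the verifier to its inputs,
and replication of the verifier. Eickmeyer et al.~\cite{EGG08} also reduce monotone circuits to closure problems
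while preserving a gap. We give each input its own copy of the circuit, whose output implies that input alone. A
rule that jumps into a copy can then be charged to the input owning the copy. This bounds the size of every
representation directly, so no structure theory of minimum representations is needed. The clauses have at most
three literals from the start.

\subsection*{Outline}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:circuit} and~\ref{sec:reduction} carry out the two steps
and prove the main theorem. Section~\ref{sec:subexp} treats sub-exponential time, and Section~\ref{sec:conclusion}
lists what remains open.

\section{Preliminaries}\label{sec:prelim}
We write $[t]=\{1,\dots,t\}$ and identify a truth assignment with its set of true variables.

\begin{definition}
A \emph{pure Horn clause} $S\lra v$ has a set $S$ of variables as its \emph{body} and a variable $v\notin S$ as its
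\emph{head}. It has $|S|+1$ literals. A set $X$ satisfies it unless $S\subseteq X$ and $v\notin X$. A \emph{pure
Horn CNF} is a conjunction of such clauses, and it is a \emph{3-CNF} if each has at most three literals. Its
\emph{models} are the sets satisfying all its clauses. Two CNFs on the same variables \emph{represent} the same
function if they have the same models.
\end{definition}

\begin{problem}
Given a pure Horn 3-CNF representing a function $h$, determine $\opt(h)$. Here $\opt(h)$ is any one of four
quantities: the minimum number of clauses, or of literals, over all pure Horn CNFs, or over all pure Horn 3-CNFs,
that represent $h$.
\end{problem}

All our statements hold for each of the four choices. An algorithm \emph{approximates $\opt(h)$ within $r$} if it
returns a number between $\opt(h)$ and $r\cdot\opt(h)$. This includes algorithms that return a representation of
such a size.

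\begin{problem}[\SSum]
Given positive integers $w_1,\dots,w_m$ and $T$ in binary, decide whether $\sum_{i\in I}w_i=T$ for some
$I\subseteq[m]$. If so, the instance is \emph{solvable}.
\end{problem}

We measure an instance by the least integer $b\ge m$ with $2^b>T+w_1+\dots+w_m$. Then $b\ge2$, and $b$ is
polynomially related to the input length. We use two classical results: \SSum{} is NP-complete under polynomial time
many-one reductions (Karp~\cite{K72}), and the $k$-th prime is $O(k\log k)$ (Chebyshev; see~\cite{HW08}). Note also
that, since every prime is at least $2$,
\begin{equation}\label{eq:primes}
  \text{a nonzero integer of absolute value below $2^b$ has fewer than $b$ prime divisors.}
\end{equation}

\section{The Minimum Monotone Satisfying Assignment Problem}\label{sec:circuit}

\begin{definition}\label{dfi:circuit}
A \emph{monotone circuit} $C$ consists of a set $Z$ of inputs and a sequence of gates, the last of which is the
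output. Each gate is the conjunction or the disjunction of two, possibly equal, inputs or earlier gates. The circuit
\emph{accepts} $A\subseteq Z$ if the output is $1$ when exactly the inputs in $A$ are $1$. We write $\kappa(C)$ for
the least size of an accepted set.
\end{definition}

Such a circuit accepts $Z$ and rejects $\emptyset$, so $1\le\kappa(C)\le|Z|$.

Fix a \SSum{} instance and a positive integer $\rho$, the desired gap. Put
\[
  g:=2m\rho,\qquad k:=4g^2b,\qquad K:=mk,\qquad\text{so that}\qquad \rho K=gk/2 .
\]
Let $\cP$ be the set of the first $k$ primes. For $p\in\cP$, let $R_p$ be the set of the $p$ residue classes modulo
$p$, viewed as subsets of $\ZZ$, and let $R$ be the union of the pairwise disjoint sets $R_p$. If $U\in R_p$ and
$a\in\ZZ$, then the translate $U-a$ is again in $R_p$.

Take one input $x(W)$ for each $W\in R$, and identify sets of inputs with subsets of $R$. For all $U,V\in R$, let
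$y_0(U,V)$ be the constant $1$ if $0\in U\cap V$, and the constant $0$ otherwise. For $i\in[m]$, define
\begin{equation}\label{eq:rec}
  y_i(U,V):=\bigwedge_{p\in\cP}\ \bigvee_{W\in R_p}\ \bigvee_{a\in\{0,w_i\}}
  \Bigl(x(W)\wedge y_{i-1}(U-a,W)\wedge y_{i-1}(V-a,W)\Bigr),
\end{equation}
and finally let
\begin{equation}\label{eq:out}
  f:=\bigwedge_{p\in\cP} y_m(T+p\ZZ,\;T+p\ZZ).
\end{equation}
The intended meaning of $y_i(U,V)$ is that some live subset sum of $w_1,\dots,w_i$ lies in both $U$ and $V$. The
class $W$ serves as a name for the preceding partial sum. When that name is unambiguous, the two occurrences of
$y_{i-1}$ in~\eqref{eq:rec} speak about the same integer.

\begin{lemma}\label{lem:complete}
If the instance is solvable, then $f(A)=1$ for some $A\subseteq R$ with $|A|\le K$.
\end{lemma}
\begin{proof}
Let $0=s_0,s_1,\dots,s_m=T$ be the partial sums of a solution, so that $s_i-s_{i-1}\in\{0,w_i\}$. Let $A$ consist of
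the classes $s_i+p\ZZ$ with $0\le i<m$ and $p\in\cP$. Then $|A|\le mk=K$. On input $A$ we have $y_i(U,V)=1$ whenever
$s_i\in U\cap V$. This is clear for $i=0$. It follows for $i\ge1$ by induction, taking $W=s_{i-1}+p\ZZ$ and
$a=s_i-s_{i-1}$ for each $p$ in~\eqref{eq:rec}. The case $i=m$ gives $f(A)=1$.
\end{proof}

\begin{lemma}\label{lem:sound}
If $f(A)=1$ for some $A\subseteq R$ with $|A|\le\rho K$, then the instance is solvable.
\end{lemma}
\begin{proof}
Evaluate all the $y_i$ on $A$. Call a prime $p\in\cP$ \emph{heavy} if $|A\cap R_p|>g$. Since $|A|\le gk/2$, fewer
than $k/2$ primes are heavy. For $i=0,\dots,m$ we construct a set $S_i$ of at most $2g$ subset sums of
$w_1,\dots,w_i$ such that, for all $U,V\in R$,
\begin{equation}\label{eq:inv}
  y_i(U,V)=1\quad\Longrightarrow\quad S_i\cap U\cap V\ne\emptyset .
\end{equation}

Take $S_0:=\{0\}$, and suppose that $S_{i-1}$ has been constructed. It has fewer than $2g^2$ unordered pairs of
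distinct elements. By~\eqref{eq:primes}, fewer than $2g^2b=k/2$ primes divide the difference of some such pair.
Hence there is a prime $p\in\cP$ that is not heavy and modulo which the elements of $S_{i-1}$ are distinct. Put
\[
  S':=\{s\in S_{i-1}: s+p\ZZ\in A\},\qquad S_i:=S'\cup(S'+w_i).
\]
The two properties of $p$ give $|S'|\le g$, so $|S_i|\le2g$.

To check~\eqref{eq:inv}, let $y_i(U,V)=1$. The conjunct of~\eqref{eq:rec} indexed by this $p$ provides
$W\in A\cap R_p$ and $a\in\{0,w_i\}$ with $y_{i-1}(U-a,W)=y_{i-1}(V-a,W)=1$. By induction, $S_{i-1}$ has an element
in $(U-a)\cap W$ and an element in $(V-a)\cap W$. As $W$ contains at most one element of $S_{i-1}$, these are the
same integer $s$. As $W\in A$, we have $s\in S'$. Thus $s+a\in S_i\cap U\cap V$.

Finally, $f(A)=1$ and~\eqref{eq:inv} show that each of the $k$ primes in $\cP$ divides $T-s$ for some $s\in S_m$.
If $T\notin S_m$, then~\eqref{eq:primes} allows at most $2gb<k$ such primes. So $T\in S_m$, and $T$ is a subset sum.
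\end{proof}

\begin{theorem}\label{thm:gap}
Given a \SSum{} instance and a positive integer $\rho$, one can compute in time polynomial in $b$ and $\rho$ a
monotone circuit $C$ and a positive integer $K$ such that $\kappa(C)\le K$ if the instance is solvable, and
$\kappa(C)>\rho K$ otherwise.
\end{theorem}
\begin{proof}
Let $C$ compute $f\vee\bigwedge_{W\in R}x(W)$. The second term only ensures that some set is accepted. It vanishes
on all sets of size at most $\rho K$, because $|R|\ge1+2+\dots+k>gk/2$. The bounds on $\kappa(C)$ therefore follow
from Lemmas~\ref{lem:complete} and~\ref{lem:sound}.

If each $y_i(U,V)$ is computed once, then \eqref{eq:rec}, \eqref{eq:out} and the second term take $O(m|R|^3)$ binary
gates. By Chebyshev's bound, $|R|=O(k^2\log k)$ and $\cP$ can be found by trial division in time polynomial in $k$.
The function computed accepts $R$ and rejects $\emptyset$, so it is not constant. Propagating the constants $y_0$
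therefore leaves a circuit as in Definition~\ref{dfi:circuit}.
\end{proof}

\section{Reduction to Pure Horn 3-CNFs and Polynomial Time Hardness}\label{sec:reduction}
Let $C$ be any monotone circuit, with input set $Z$, with $N$ gates, and with output gate $o$. Let $t$ be a positive
integer. Our variables are the inputs $z\in Z$, a copy $q^z$ of each gate $q$ for each $z\in Z$, and source
variables $v_1,\dots,v_t$. All copies of the circuit share their inputs, so for $u\in Z$ we put $u^z:=u$. For every
$z\in Z$, take the following clauses:
\[
  \begin{array}{cll}
    \textrm{(a)} & u_1^z\wedge u_2^z\lra q^z                   & \text{for each gate } q=u_1\wedge u_2;\\[2mm]
    \textrm{(b)} & u_1^z\lra q^z\ \text{ and }\ u_2^z\lra q^z\qquad & \text{for each gate } q=u_1\vee u_2;\\[2mm]
    \textrm{(c)} & o^z\lra z;                                  & \\[2mm]
    \textrm{(d)} & v_j\lra z                                   & \text{for each } j\in[t].
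  \end{array}
\]

\begin{definition}
Let $\Phi$ be the pure Horn 3-CNF formed by these clauses, and let $h$ be the function it represents. The
\emph{block} $B_z$ consists of $z$ and the copies $q^z$ of all gates $q$.
\end{definition}

The blocks partition the variables other than the sources. There are $n=t+(N+1)|Z|$ variables, $t|Z|$ clauses of
type (d), and at most
\[
  M:=(2N+1)|Z|
\]
clauses of the other types.

\subsection{Correctness of the Reduction}

\begin{lemma}\label{lem:upper}
Some pure Horn 3-CNF with at most $t\kappa(C)+M$ clauses represents $h$.
\end{lemma}
\begin{proof}
Let $A$ be an accepted set of size $\kappa(C)$, and delete from $\Phi$ the clauses $v_j\lra z$ with $z\notin A$.
Consider a model of the remaining clauses that contains some $v_j$. It contains $A$. By (a), (b) and induction along
the circuit, it contains every copy of every gate that evaluates to $1$ on $A$. In particular it contains every
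$o^z$, and so by (c) it contains $Z$. Thus the remaining clauses imply the deleted ones.
\end{proof}

\begin{lemma}\label{lem:lower}
Every pure Horn CNF $\Upsilon$ representing $h$ has at least $t\kappa(C)$ clauses.
\end{lemma}
\begin{proof}
Let $\Upsilon_j$ be the set of clauses of $\Upsilon$ whose body contains $v_j$ and no other source. These $t$ sets
are disjoint, so it suffices to show that $|\Upsilon_j|\ge\kappa(C)$ for each $j$.

The union of $\{v_j\}$ and all the blocks is a model of $\Phi$, and hence of $\Upsilon$. So the head of each clause
in $\Upsilon_j$ lies in a block. Let
\[
  A:=\{z\in Z: B_z\text{ contains the head of a clause in }\Upsilon_j\}.
\]
Then $|A|\le|\Upsilon_j|$, and it remains to prove that $C$ accepts $A$. Suppose that it does not. Then $A\ne Z$. Put
\[
  X:=\bigcup_{z\in A}B_z\ \cup\ \{q^z: z\in Z\setminus A,\ q\text{ is a gate that evaluates to $1$ on }A\},
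\]
and note that $X\cap Z=A$.

The set $X$ is a model of $\Phi$. Indeed, the clauses taken for $z\in A$ have their heads in $X$. For $z\notin A$,
clauses (a) and (b) hold because the copy is evaluated correctly on $A$, clause (c) holds because $o^z\notin X$,
and clauses (d) hold because $X$ contains no source. Hence $X$ is a model of $\Upsilon$.

Now consider a clause of $\Upsilon$ whose body lies in $X\cup\{v_j\}$. Either its body lies in $X$ or the clause
belongs to $\Upsilon_j$. In both cases its head lies in $X$. So $X\cup\{v_j\}$ is also a model of $\Upsilon$. But
this set violates the clause $v_j\lra z$ of $\Phi$ for any $z\in Z\setminus A$, a contradiction.
\end{proof}

Every clause has at least one literal, and those in Lemma~\ref{lem:upper} have at most three. Since $\kappa(C)\ge1$,
the two lemmas give the following for all four meanings of $\opt$.

\begin{corollary}\label{cor:sandwich}
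If $t\ge M$, then $t\kappa(C)\le\opt(h)\le6t\kappa(C)$. \qed
\end{corollary}

\subsection{The Hardness Result}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for every $\varepsilon\in(0,1]$. Unless $\PT=\NP$, neither
the minimum number of clauses nor the minimum number of literals of a pure Horn function on $n$ variables can be
approximated in polynomial time within $n^{c\varepsilon}$, even if the input is a pure Horn 3-CNF with at most
$n^{1+\varepsilon}$ clauses. This is so whether the minimum ranges over pure Horn CNFs or over pure Horn 3-CNFs.
\end{theorem}
\begin{proof}
Given a \SSum{} instance, apply Theorem~\ref{thm:gap} with $\rho=6b$. The resulting circuit has $3\le M\le b^D$ for
an absolute constant $D\ge1$. Put $c:=1/(3D)$, and build $\Phi$ with $t:=M^{\lceil1/\varepsilon\rceil}$. For fixed
$\varepsilon$ this takes polynomial time.

We have $t<n\le t+M\le2t$ and $M\le n^\varepsilon$, so $\Phi$ has at most $(t+1)M\le n^{1+\varepsilon}$ clauses.
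Also $n\le2t\le M^{3/\varepsilon}\le b^{3D/\varepsilon}$, that is,
\begin{equation}\label{eq:size}
  n^{c\varepsilon}\le b .
\end{equation}
By Corollary~\ref{cor:sandwich},
\begin{align*}
  \text{the instance is solvable}     &\ \Longrightarrow\ \opt(h)\le6tK,\\
  \text{the instance is not solvable} &\ \Longrightarrow\ \opt(h)>6btK .
\end{align*}
By~\eqref{eq:size}, an approximation of $\opt(h)$ within $n^{c\varepsilon}$ is at most $6btK$ exactly when the
instance is solvable. Computing it in polynomial time would thus put \SSum{} in $\PT$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} contains the polynomial time results of~\cite{BG14}. The factor written there as
$2^{\log^{1-o(1)}n}$ is $2^{(\log s)^{1-(\log\log s)^{-\gamma}}}$, with $s$ a fixed power of $n$ and
$0<\gamma<1/2$. This is $n^{o(1)}$, and so is below $n^{c\varepsilon}$ for large $n$. That paper also takes all CNFs
to be prime and irredundant, meaning that no literal or clause can be deleted without changing the function. Such
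deletions can be carried out in polynomial time and only shorten a formula, so this convention affects neither the
minima nor the restrictions on the input.
\end{remark}

\section{Sub-exponential Time Hardness}\label{sec:subexp}
The Exponential Time Hypothesis (ETH) of Impagliazzo and Paturi~\cite{IP01} implies that 3-SAT on $\nu$ variables
cannot be decided in time $2^{o(\nu)}$. Our reduction needs much less than this, so we first state its consequence
without any hypothesis. Let $c$ be as in the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:subexp}
For all $\varepsilon\in(0,1]$ and $\alpha\in(0,1)$ there is a $\delta\in(0,1)$ with the following property. If
$\opt(h)$ can be approximated within $n^{c\varepsilon}$ in time $O(\exp(n^\delta))$ on pure Horn 3-CNFs with $n$
variables and at most $n^{1+\varepsilon}$ clauses, then 3-SAT on $\nu$ variables can be decided in time
$2^{O(\nu^\alpha)}$.
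\end{theorem}
\begin{proof}
A 3-CNF on $\nu\ge2$ variables has $O(\nu^3)$ distinct clauses. It therefore reduces in polynomial time to a \SSum{}
instance with $b\le\nu^{E}$, for an absolute constant $E\ge1$. The proof of Theorem~\ref{thm:main} decides this
instance with polynomial work and one call to the approximation algorithm. For $\delta:=\alpha c\varepsilon/E$,
inequality~\eqref{eq:size} gives $n^\delta\le b^{\alpha/E}\le\nu^\alpha$.
\end{proof}

\begin{corollary}\label{cor:eth}
Assume the ETH, or merely that for some $\alpha\in(0,1)$ there is no $2^{O(\nu^\alpha)}$ time algorithm for 3-SAT.
Then for every $\varepsilon\in(0,1]$ there is a $\delta\in(0,1)$ such that $\opt(h)$ cannot be approximated within
$n^{c\varepsilon}$ in time $O(\exp(n^\delta))$, even on pure Horn 3-CNFs with at most $n^{1+\varepsilon}$ clauses.
\qed
\end{corollary}

This implies both sub-exponential time theorems of~\cite{BG14}. Under the ETH, the first excludes a factor
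$O(\log^\vartheta n)$ in time $\exp(n^\delta)$, for some $\vartheta,\delta>0$, on 3-CNFs of nearly linear size. The
second excludes a factor $O(\log n)$ within a time bound of the form $\exp(n^{o(1)})$, on 3-CNFs with $O(n^2)$
clauses.

\section{Conclusion}\label{sec:conclusion}
The recurrence~\eqref{eq:rec} and the clauses (a)--(d) give all the hardness theorems of~\cite{BG14}, with a
polynomial factor in each. A reader who prefers to take PCPs for granted can replace Section~\ref{sec:circuit} by the
theorem of Dinur and Safra on monotone circuits; Corollary~\ref{cor:sandwich} then gives a factor of the original
form $2^{\log^{1-o(1)}n}$.

Our constants $c$ and $\delta$ are small, and we have not tried to optimize them. It remains open whether the factor
$n^{1-\eta}$ is hard for every $\eta>0$, which would nearly match the algorithms for clauses in~\cite{HK93,BCM26}.
The question raised in~\cite{BG14} about constant factors in time $\exp(o(n))$ is also untouched. Finally, the depth
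of our circuits grows with $m$, so Theorem~\ref{thm:gap} gives no new bound for constant depth circuits or for
\textsc{Label-Cover}.

\end{document}
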